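\documentclass[12pt,leqno,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\bfe}{\boldsymbol e}
\newcommand{\bbf}{\boldsymbol f}
\newcommand{\bg}{\boldsymbol g}
\newcommand{\bh}{\boldsymbol h}
\newcommand{\bk}{\boldsymbol k}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bB}{\boldsymbol B}
\newcommand{\bF}{\boldsymbol F}
\newcommand{\bJ}{\boldsymbol J}
\newcommand{\bV}{\boldsymbol V}
\newcommand{\bW}{\boldsymbol W}
\newcommand{\bbeta}{\boldsymbol\beta}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\var}{\varepsilon}
\newcommand{\intl}{\int\limits}
\newcommand{\finis}{\hfill\rule{0.2cm}{0.2cm}\par\medskip}

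\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Blow-up on sets of dimension close to three for the $3D$
non-stationary Hall magnetohydrodynamic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth finite energy solutions of the resistive Hall system, and of
the viscous and resistive Hall-MHD system on $\R^3$, whose magnetic field becomes
unbounded in finite time. The only force is an arbitrarily small electromotive
force in the subcritical class $L^1_tC^{1,\alpha}_x\cap L^q_tL^\infty_x$ with
$\alpha>0$, $q>2$. The Hausdorff dimension of the singular set can be arbitrarily
close to three, while the velocity remains H\"older continuous.

\noindent{\bf keywords:} Hall-MHD equations, finite time blow-up, singular set,
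whistler waves
\end{abstract}

\section{Introduction and the main theorems}

This paper is concerned with singularities of the non-stationary Hall
magnetohydrodynamics (Hall-MHD) system in $\R^3\times(0,T)$,
\begin{align}
\partial_t\bv+(\bv\cdot\nabla)\bv-\Delta\bv
 &=-\nabla p+(\nabla\times\bB)\times\bB+\bbf,\label{1.1}\\
\partial_t\bB+\nabla\times(\bB\times\bv)-\Delta\bB
 &=-\nabla\times((\nabla\times\bB)\times\bB)+\nabla\times\bg,\label{1.2}\\
\nabla\cdot\bv&=0,\quad\nabla\cdot\bB=0.\label{1.3}
\end{align}
The unknowns are the velocity $\bv$, the magnetic field $\bB$ and the pressure
$p$. The body force $\bbf$ and the electromotive force $\bg$ are given. If the
ions are held at rest, one is left with the Hall system, also known as electron
MHD,
\begin{equation}\label{1.4}
\cN(\bB):=\partial_t\bB-\Delta\bB+\nabla\times((\nabla\times\bB)\times\bB)
=\nabla\times\bg,\qquad\nabla\cdot\bB=0.
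\end{equation}
The Hall term accounts for the drift of the electrons relative to the ions, and it
is the dominant nonlinearity at small scales. See \cite{ach} for a derivation and
for global weak solutions, and \cite{cdl,cl,do} for local smooth solutions and
continuation criteria.

The basic regularity question is whether the Hall term can overcome the
resistivity and create a singularity. Chae and Wolf proved that stationary weak
solutions on the plane are smooth \cite{cw3}, and they found stationary solutions
on $\R^3$ whose singular set has dimension at most one \cite{cw1} (see \cite{zz}
for bounded stationary fields). For the non-stationary system on the plane they
obtained the dimension bound two, for all $\bg$ in a subcritical Morrey space, and
they left the problem on $\R^3$ open \cite{cw2}. In the opposite direction,
blow-up and ill-posedness are known when the resistivity is removed
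\cite{cwe,jo}. The recent blow-up for the Navier-Stokes equations with a smooth
force \cite{oai,lr} yields a singular solution of \eqref{1.1}--\eqref{1.3} with
$\bB\equiv{\bf 0}$, in which the Hall term plays no role. To our knowledge, no
singularity of \eqref{1.4} on $\R^3$ with a subcritical force was known.

We show that such singularities exist, both for \eqref{1.4} and for
\eqref{1.1}--\eqref{1.3} with $\bbf={\bf 0}$, and that they can fill a set of
almost full dimension. The mechanism is the following. A constant field of
strength $M\gg1$ carries dispersive (whistler) waves. A wave of unit wavelength
has speed about $M$ and is damped in unit time, so it travels about $M$
wavelengths. If it converges to a point, its amplitude grows on the way by a
factor of up to $M^{3/2}$. Since $M^{3/2}\gg M$, a \emph{small} force can launch a
wave which ends up much \emph{stronger than the field that carries it}. This wave
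is not a small perturbation, but two cancellations in the Hall term allow us to
compute it to any order. On a much smaller scale it looks like a constant field of
strength $M^{33/32}$, and the step can be repeated.

Several ingredients have earlier sources. The scheme of adding infinitely many
layers, and putting all errors into a force in $L^1_tC^{1,\alpha}_x$, follows
C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{cm,cmz}. They treated the Euler
equations and the Navier-Stokes equations with dissipation of small order, and
their layers grow by vortex stretching. Growth by dispersive focusing goes back to
\cite{bs}, and whistler wave packets were used in \cite{jo}. Our expansion belongs
to nonlinear geometric optics for large amplitudes, cf.\ \cite{jmr}. The
repetition of a blow-up step along a Cantor set is an idea of Scheffer \cite{sch}.

Each single wave will be axisymmetric. Let $(r,\theta,z)$ be cylindrical
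coordinates, and put
\[
\{f,h\}=\partial_rf\,\partial_zh-\partial_zf\,\partial_rh,\qquad
\Delta_*=\partial_r^2-r^{-1}\partial_r+\partial_z^2 .
\]
To a pair $U=(\Phi,\Psi)$ of functions of $(r,z,t)$ we attach the solenoidal field
\[
[U]=\nabla\Phi\times\nabla\theta+\Psi\nabla\theta .
\]
If $\bB=[U]$, then $\bJ=\nabla\times\bB=[(\Psi,-\Delta_*\Phi)]$ and
$\Delta\bB=[\Delta_*U]$, and $\bB\cdot\nabla f=r^{-1}\{\Phi,f\}$ for axisymmetric
$f$. The $\theta$-component of $\bJ\times\bB$ is $r^{-2}\{\Phi,\Psi\}$, and
$\nabla\theta\cdot\nabla\times(\bJ\times\bB)
=\bB\cdot\nabla(\bJ\cdot\nabla\theta)-\bJ\cdot\nabla(\bB\cdot\nabla\theta)$.
Hence $\nabla\times(\bJ\times\bB)=[Q(U,U)]$, where $Q$ is the symmetric bilinear
map with
\begin{equation}\label{1.5}
Q(U,U)=\Big(r^{-1}\{\Phi,\Psi\},\
-r\{\Phi,r^{-2}\Delta_*\Phi\}-r\{\Psi,r^{-2}\Psi\}\Big).
\end{equation}
Since $\bfe_3=[(r^2/2,0)]$, the field $\bB=\bfe_3+[U]$ satisfies, for any $M>0$,
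\begin{equation}\label{1.6}
\partial_t\bB-M^{-1}\Delta\bB+\nabla\times((\nabla\times\bB)\times\bB)
=[\cL U+Q(U,U)],
\end{equation}
where
\begin{equation}\label{1.7}
\cL U=\Big(\partial_t\Phi+\partial_z\Psi-M^{-1}\Delta_*\Phi,\
\partial_t\Psi-\partial_z\Delta_*\Phi-M^{-1}\Delta_*\Psi\Big).
\end{equation}
By analogy with \cite{cw3}, the equation $\cL U+Q(U,U)=0$ will be referred to as
the $\Phi$-$\Psi$-\emph{system}.

\begin{defin}
1. For $0<\alpha<1$ we set
\[
\|\bg\|_{\cX_\alpha}=\|\bg\|_{L^1(0,T;\,C^{1,\alpha}(\R^3))}
+\|\bg\|_{L^q(0,T;\,L^\infty(\R^3))},\qquad q=\frac2{1-\alpha}>2 .
\]

2. Let $\bB$ be smooth in $\R^3\times[0,T)$. Its \emph{singular set}
$\Sigma(\bB)$ consists of all $x_0\in\R^3$ such that $\bB$ is unbounded in every
neighborhood of $(x_0,T)$. We say that $\bB$ has \emph{finite energy} if
$\bB\in L^\infty(0,T;L^2)\cap L^2(0,T;W^{1,2})$.
\end{defin}

\begin{rem}\label{rem1.2}
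The system \eqref{1.4} is invariant under the scaling
$\bB(\lambda x,\lambda^2t)$, $\lambda\bg(\lambda x,\lambda^2t)$. Both norms in
$\cX_\alpha$ lie $\alpha$ derivatives on the subcritical side of this scaling. Such
a force is not singular by itself: the solution of the heat equation with source
$\nabla\times\bg$ and zero initial value is bounded in $C^\alpha$ by
$c\|\bg\|_{\cX_\alpha}$. Moreover, on every parabolic cylinder $Q_\varrho$ of
radius $\varrho$ H\"older's inequality gives
\[
\intl_{Q_\varrho}|\bg|^2\le c\,\|\bg\|^2_{\cX_\alpha}\,\varrho^{3+2\alpha}.
\]
This is the form which the Morrey condition of \cite[Theorem 4.1]{cw3} and of
\cite{cw2} takes for the non-stationary problem on $\R^3$.
\end{rem}

We begin with the result for the Hall system. Here $\mathscr H^d$ is the
$d$-dimensional Hausdorff measure on $\R^3$.

\begin{thm}\label{thm1.3}
Let $\frac32\le d<3$, $\alpha=(3-d)/750$ and $\var>0$. There exist $0<T<1$ and
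fields $\bB,\bg\in C^\infty(\R^3\times[0,T))$, vanishing for $|x|\ge1$, which
solve \eqref{1.4} and have the following properties.
\begin{itemize}
\item[\rm(i)] $\|\bg\|_{\cX_\alpha}\le\var$, and $\bB$ has finite energy.
\item[\rm(ii)] $(T-t)^{-\alpha}\le\|\bB(t)\|_{L^\infty}\le(T-t)^{-2\alpha}$ for
all $0\le t<T$.
\item[\rm(iii)] $\mathscr H^d(\Sigma(\bB))>0$, and $\bB$ extends smoothly to $t=T$
outside the compact set $\Sigma(\bB)$.
\end{itemize}
\end{thm}

The same singularities occur in the full system, with no force acting on the
fluid.

\begin{thm}\label{thm1.4}
Let $d,\alpha,\var$ be as above. There exist $0<T<1$ and a smooth solution
$(\bv,p,\bB)$ of \eqref{1.1}--\eqref{1.3} in $\R^3\times[0,T)$ with
$\bbf={\bf 0}$ and $\bv(0)={\bf 0}$, such that $\bB$ and $\bg$ are smooth, vanish
for $|x|\ge1$, and satisfy {\rm(i)--(iii)}. The velocity has finite energy and
belongs to $L^\infty(0,T;C^{9/10}(\R^3))$. The field $\bB+\nabla\times\bv$ is
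bounded, so that the vorticity blows up exactly on $\Sigma(\bB)$.
\end{thm}

\begin{rem}
1. For suitable weak solutions of the Navier-Stokes and the classical MHD
equations the singular set has one-dimensional measure zero \cite{ckn,hx}. By
Theorem \ref{thm1.4}, a partial regularity theorem for
\eqref{1.1}--\eqref{1.3} which admits all subcritical Morrey forces, and applies
to smooth solutions at their first singular time, cannot have a dimension bound
below three. Three is the value suggested by the scale invariant quantity
$\varrho^{-3}\int_{Q_\varrho}|\nabla\bB|^2$.

2. The singularities are caused by the Hall term. If it is deleted, the same data
and the same force produce a bounded solution (Remark \ref{rem5.1}).

3. Our force is smooth for $t<T$, but it is unbounded as $t\to T$. We do not decide
whether \eqref{1.4} can blow up with $\bg={\bf 0}$, or with $\bg$ smooth up to
$t=T$. Nor do we settle the problem on the plane, where focusing gains only the
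factor $M$.
\end{rem}

\section{Converging waves for the $\Phi$-$\Psi$-system}

In this section we solve the $\Phi$-$\Psi$-system up to an explicit small source
and an error of arbitrarily high order. Let $M\ge2^8$, $a\in[\frac12,2]$, and
\[
K=M^{1/8},\qquad\Lambda=K^{7/4}=M^{7/32}.
\]
All constants are independent of $M$ and $a$. We write $X=(r,z)$, $R=|X|$,
$\tau=-t$ and $y=X/\tau$, and we work in the region $r>0$, $t\le-K$. In this
section $\nabla=(\partial_r,\partial_z)$.

The whistler dispersion relation is $\omega(\xi)=\xi_2|\xi|$, $\xi\in\R^2$. At the
point $\xi_*=(-1,1)$ one has
\[
\nabla\omega(\xi_*)=-y_*,\quad y_*:=\tfrac1{\sqrt2}(1,-3),\qquad
\det\nabla^2\omega(\xi_*)=\tfrac12 .
\]
Hence there are a closed disc $D$ with center $y_*$ and radius at most $\frac15$,
and a smooth map $\xi(y)$ defined near $D$, such that $\xi(y_*)=\xi_*$,
$\nabla\omega(\xi(y))=-y$ and $\xi_2(y)\ge\frac12$. Define
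\[
\varphi(X,t)=X\cdot\xi(y)+\tau\,\omega(\xi(y)),\qquad\kappa=|\xi(y)| .
\]
As $X+\tau\nabla\omega(\xi)=0$, we have
\begin{equation}\label{2.1}
\nabla\varphi=\xi,\qquad\partial_t\varphi=-\xi_2\kappa,\qquad
\kappa\,\frac Xt=\kappa\nabla\omega(\xi)=(0,\kappa^2)+\xi_2\,\xi .
\end{equation}
The oscillations will live in the cone $\Gamma$, and they leave a mean field
behind in the larger set $\hat\Gamma$, where
\begin{align*}
\Gamma&=\{(X,t):\ K\le\tau\le M,\ X\in\tau D\},\\
\hat\Gamma&=\{(X,t):\ K\le\tau\le M,\ X\in\sigma D
\text{ for some }\sigma\in[\tau,M]\}.
\end{align*}
Since $2\le|y|\le3$ and $y_1\ge\frac12$ on $D$,
\begin{equation}\label{2.2}
2K\le2\tau\le R\le3M,\quad r\ge R/6\quad\text{on }\hat\Gamma,\qquad
R\le3\tau\quad\text{on }\Gamma .
\end{equation}

For $\mu\in\R$ let $S^\mu$ be the class of smooth complex functions $f(X,t)$,
depending on $M$ and $a$, which are supported in $\hat\Gamma$ and satisfy
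\[
|\partial^\gamma_{X,t}f|\le c_\gamma\,\Lambda\,R^{-\frac12-\mu-|\gamma|}
\qquad\text{for all multi-indices }\gamma .
\]
Those which are supported in $\Gamma$ form the class $S^\mu_\Gamma$. By
\eqref{2.2}, a derivative, a factor $r^{-1}$ or a factor $M^{-1}$ raises $\mu$ by
one, and a factor $r$ lowers it by one. Multiplication by a smooth function of $y$
preserves $S^\mu_\Gamma$. Because $\Lambda\le R^{7/4}$ on $\hat\Gamma$,
\begin{equation}\label{2.3}
S^\mu\cdot S^\nu\subset S^{\mu+\nu-5/4}.
\end{equation}

Next, $\cW^\mu$ denotes the class of sums
\[
f=\sum_{|j|\le j_0}f_je^{ij\varphi},\qquad f_{-j}=\overline{f_j},\quad
f_0\in S^\mu,\quad f_j\in S^\mu_\Gamma\ \ (j\ne0),
\]
with $j_0$ independent of $M$. The coefficients are regarded as part of the data.
They are multiplied by convolution, and a derivative acts by
$(\partial f)_j=\partial f_j+ij(\partial\varphi)f_j$. We call $f_0$ the
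\emph{mean} of $f$. Derivatives map $\cW^\mu$ into itself, so that the real
function represented by $f\in\cW^\mu$ satisfies
\begin{equation}\label{2.4}
|\partial^\gamma_{X,t}f|\le c_\gamma\,\Lambda R^{-\frac12-\mu}.
\end{equation}
The same symbols are used for pairs. For $A\in S^\mu_\Gamma$ and for a pair
$E=(E',E'')\in\cW^\mu$ we define
\[
P(A)=\big(Ae^{i\varphi}+\overline Ae^{-i\varphi}\big)(1,\kappa),\qquad
\rho(E)=\kappa E'_1+E''_1 .
\]
Thus $P(A)$ is a whistler wave with amplitude $A$, and $\rho(E)$ is the part of
$E$ which is in resonance with it. Finally, let
\[
\cT A=\partial_tA+\frac Xt\cdot\nabla A+\frac A{2t}+\frac{\kappa^2}MA .
\]
In the variables $(y,\tau)$ this operator reads
$\cT=-\partial_\tau-(2\tau)^{-1}+M^{-1}\kappa(y)^2$.

Fix $\chi\in C^\infty_c(D)$ with $\chi=1$ near $y_*$, and $\zeta\in C^\infty(\R)$
with $\zeta=1$ on $(-\infty,\frac12]$ and $\zeta=0$ on $[1,\infty)$, both real
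valued. Our leading amplitude and our source are
\begin{equation}\label{2.5}
A_*=\frac a4\,\Lambda\,\tau^{-1/2}e^{\kappa^2\tau/M}\chi(y)\,\zeta(\tau/M),\qquad
G=4(\cT A_*)\cos\varphi .
\end{equation}
Then $A_*\in S^0_\Gamma$ and $G\in\cW^1$. Only the derivative of $\zeta$
contributes to $\cT A_*$. Hence $R\ge2\tau\ge M$ on the support of $G$, and
\eqref{2.4} gives
\begin{equation}\label{2.6}
|\partial^\gamma_{X,t}G|\le c_\gamma\,\Lambda M^{-3/2}.
\end{equation}

\begin{thm}\label{thm2.1}
For every $N\in\N$ there is a pair $U\in\cW^0$ such that
\[
U-P(A_*)\in\cW^{1/4},\qquad \cL U+Q(U,U)-(G,0)\in\cW^N .
\]
\end{thm}

We prepare the proof by two lemmas. Note that $\cL$ acts on each coefficient
separately.

\begin{lem}\label{lem2.2}
Let $V\in\cW^\mu$ and $A\in S^\mu_\Gamma$. Then for $j\neq0$
\begin{equation}\label{2.7}
(\cL V)_j-ij\xi_2L_jV_j\in S^{\mu+1}_\Gamma,\qquad
L_j=\begin{pmatrix}-\kappa&1\\ j^2\kappa^2&-\kappa\end{pmatrix}.
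\end{equation}
Furthermore,
\begin{equation}\label{2.8}
\cL P(A)\in\cW^{\mu+1},\qquad\rho(\cL P(A))-2\kappa\,\cT A\in S^{\mu+2}_\Gamma .
\end{equation}
\end{lem}

{\bf Proof}: By \eqref{1.7} and \eqref{2.1}, $ij\xi_2L_jV_j$ collects the terms
without a factor $r^{-1}$ or $M^{-1}$ in which all derivatives fall on the
exponential. Every other term gains at least one order. This proves \eqref{2.7}.
The first part of \eqref{2.8} follows, since $L_1(1,\kappa)^\top=0$. For the second
part we use
\[
\Delta_*(Ae^{i\varphi})=e^{i\varphi}\big(-\kappa^2A
+i(2\xi\cdot\nabla A+A\Delta_*\varphi)+\Delta_*A\big).
\]
Modulo $S^{\mu+2}_\Gamma$, the two components of $(\cL P(A))_1$ are therefore
\begin{align*}
&\partial_tA+\partial_z(\kappa A)+M^{-1}\kappa^2A,\\
&\partial_t(\kappa A)+\partial_z(\kappa^2A)
+\xi_2(2\xi\cdot\nabla A+A\Delta_*\varphi)+M^{-1}\kappa^3A .
\end{align*}
We multiply the first by $\kappa$ and add the second. By \eqref{2.1} the result is
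\[
2\kappa\Big(\partial_tA+\frac Xt\cdot\nabla A+\frac{\kappa^2}MA\Big)
+\big(\partial_t\kappa+3\kappa\partial_z\kappa+\xi_2\Delta_*\varphi\big)A .
\]
Take the divergence in $X$ of the last identity in \eqref{2.1}. Since
$\xi\cdot\nabla\xi_2=\kappa\partial_z\kappa$, and
$\partial_t\kappa+t^{-1}X\cdot\nabla\kappa=0$, we obtain
\[
\frac{2\kappa}t=\partial_t\kappa+3\kappa\partial_z\kappa
+\xi_2(\partial_r^2\varphi+\partial_z^2\varphi).
\]
The first component of the same identity says $\xi_1\xi_2/r=\kappa/t$.
Subtracting, we find
$\partial_t\kappa+3\kappa\partial_z\kappa+\xi_2\Delta_*\varphi=\kappa/t$, and
\eqref{2.8} follows. \finis

The next lemma contains the two cancellations in the Hall term.

\begin{lem}\label{lem2.3}
{\rm(a)} If $U\in\cW^\mu$ and $V\in\cW^\nu$, then $Q(U,V)\in\cW^{\mu+\nu+3/4}$.

\noindent{\rm(b)} If $A\in S^\mu_\Gamma$ and $\tilde A\in S^\nu_\Gamma$, then the
mean of $Q(P(A),P(\tilde A))$ belongs to $S^{\mu+\nu+7/4}$.
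\end{lem}

{\bf Proof}: (a) As $\{\varphi,\varphi\}=0$, we have
\[
\{f_je^{ij\varphi},h_ke^{ik\varphi}\}=e^{i(j+k)\varphi}
\big(\{f_j,h_k\}+ijf_j\{\varphi,h_k\}+ikh_k\{f_j,\varphi\}\big).
\]
In each term a derivative falls on a coefficient. Thus \eqref{2.3} yields
$\{\cW^\mu,\cW^\nu\}\subset\cW^{\mu+\nu-1/4}$. The powers of $r$ in \eqref{1.5}
give one more order.

(b) Write $P(A)=(f,\kappa f)$ and $P(\tilde A)=(h,\kappa h)$. For any function
$\psi$,
\[
\{f,\psi h\}+\{h,\psi f\}=\{fh,\psi\}.
\]
Moreover, $\Delta_*f+\kappa^2f\in\cW^{\mu+1}$ and
$\Delta_*h+\kappa^2h\in\cW^{\nu+1}$. By the proof of (a) we conclude that, modulo
$\cW^{\mu+\nu+7/4}$,
\[
2Q(P(A),P(\tilde A))=\Big(r^{-1}\{fh,\kappa\},\
r\{fh,\kappa^2r^{-2}\}-r\{\kappa^2fh,r^{-2}\}\Big).
\]
The mean of the right-hand side is obtained by replacing $fh$ with
$(fh)_0\in S^{\mu+\nu-5/4}_\Gamma$. Each of the two derivatives in a bracket then
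gains one order, and the powers of $r$ gain a third. \finis

{\bf Proof of Theorem \ref{thm2.1}}: Call a pair $U$ \emph{admissible} if
\[
U=P(A)+U^\sharp+U_0,\qquad A\in S^0_\Gamma,\quad U^\sharp\in\cW^{3/4},\quad
U_0\in S^{1/2},
\]
where $U^\sharp$ has mean zero. The admissible pairs form a linear subspace of
$\cW^0$. The error $E(U)=\cL U+Q(U,U)-(G,0)$ obeys
\begin{equation}\label{2.9}
E(U+V)=E(U)+\cL V+Q(2U+V,V).
\end{equation}
For $s\ge0$ let $\cE^s$ be the class of all pairs $E$ with
\[
E\in\cW^{s+3/4},\qquad\rho(E)\in S^{s+5/4}_\Gamma,\qquad E_0\in S^{s+3/2}.
\]

1. We claim that
\begin{equation}\label{2.10}
Q(U,P(\tilde A))\in\cE^s\qquad\text{if $U$ is admissible and }
\tilde A\in S^s_\Gamma .
\end{equation}
To see this, apply Lemma \ref{lem2.3} to the three parts of $U$. The term
$Q(P(A),P(\tilde A))$ lies in $\cW^{s+3/4}$, contains only the modes $0,\pm2$, and
has mean in $S^{s+7/4}$. The term $Q(U^\sharp,P(\tilde A))$ lies in $\cW^{s+3/2}$.
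The term $Q(U_0,P(\tilde A))$ lies in $\cW^{s+5/4}$ and has mean zero. This proves
\eqref{2.10}.

Since $\rho((G,0))=2\kappa\cT A_*$, it follows from \eqref{2.8} and \eqref{2.10}
that $E(P(A_*))\in\cE^0$. Now suppose that $U$ is admissible and $E(U)\in\cE^s$ for
some $s\ge0$. We shall add to $U$ three admissible corrections $V\in\cW^{1/4}$,
after which the error belongs to $\cE^{s+1/4}$. Repeating this $4N$ times proves
the theorem. In each step, $U$ and $E=E(U)$ denote the current pair and its error.

2. \emph{The non-resonant modes.} For $j\ge2$ we have
$\det L_j=(1-j^2)\kappa^2\ne0$. Define $V\in\cW^{s+3/4}$ by $V_0=0$,
$V_{-j}=\overline{V_j}$ and
\[
V_1=-(i\xi_2)^{-1}(0,E'_1),\qquad V_j=-(ij\xi_2L_j)^{-1}E_j\quad(j\ge2).
\]
Then $E_1+i\xi_2L_1V_1=(0,\rho(E))$. By Lemma \ref{lem2.3}\,(a),
$Q(2U+V,V)\in\cW^{s+3/2}$. Hence \eqref{2.7} and \eqref{2.9} show that the new
error satisfies
\[
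E\in\cW^{s+5/4},\qquad E_0\in S^{s+3/2}.
\]

3. \emph{The mean.} Applying Lemma \ref{lemA.2} twice, we find a non-oscillating
pair $V=(\Phi_0,\Psi_0)\in S^{s+1/2}$ with
\[
\partial_t\Psi_0=-E''_0,\qquad\partial_t\Phi_0=-E'_0-\partial_z\Psi_0 .
\]
By \eqref{1.7}, $E_0+\cL V\in S^{s+7/2}$. The term $Q(2U+V,V)$ belongs to
$\cW^{s+5/4}$, and its mean is $Q(2U_0+V,V)\in S^{s+7/4}$. Thus the new error
satisfies
\[
E\in\cW^{s+5/4},\qquad E_0\in S^{s+7/4}.
\]

4. \emph{The resonant mode.} Put $s'=s+\frac14>0$. As
$\rho(E)\in S^{s'+1}_\Gamma$, Lemma \ref{lemA.1} provides
$\tilde A\in S^{s'}_\Gamma$ with $2\kappa\cT\tilde A=-\rho(E)$. Let
$V=P(\tilde A)$. By \eqref{2.8},
\[
E+\cL V\in\cW^{s'+1},\quad\rho(E+\cL V)\in S^{s'+2}_\Gamma,\quad
(E+\cL V)_0=E_0\in S^{s'+3/2}.
\]
So $E+\cL V\in\cE^{s'}$. By \eqref{2.10}, also $Q(2U+V,V)\in\cE^{s'}$. In view of
\eqref{2.9} the new error lies in $\cE^{s+1/4}$. \finis

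\section{Amplification of a strong constant field}

We now return to \eqref{1.4}. The following theorem is the step which will be
iterated.

\begin{thm}\label{thm3.1}
There are absolute constants $M_*$ and $c_0$ with the following property. Let
$\bb\in\R^3$ with $M=|\bb|\ge M_*$, and let $a\in[\frac12,2]$. Then there exist
$\bw,\bh\in C^\infty(\R^3\times(-\infty,0])$, supported in
$\{|x|\le4M\}\times[-1,0]$, such that
\begin{align}
&\cN(\bb+\bw)=\nabla\times\bh,\qquad\nabla\cdot\bw=0,\label{3.1}\\
&|\nabla^l\bw|\le c_0M^{33/32},\qquad|\partial_t\bw|\le c_0M^{65/32}
\qquad(0\le l\le3),\label{3.2}\\
&|\nabla^l\bh|\le c_0M^{-9/32}\qquad(0\le l\le2),\label{3.3}\\
&\tfrac23\,aM^{33/32}\le|\bb+\bw(x,0)|\le\tfrac43\,aM^{33/32}
\qquad\text{for }|x|\le1.\label{3.4}
\end{align}
\end{thm}

{\bf Proof}: 1. The operator $\cN$ commutes with rotations, so we may assume
$\bb=M\bfe_3$. Take $U=(\Phi,\Psi)$ from Theorem \ref{thm2.1} with $N=40$, and let
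$E=(E',E'')\in\cW^{40}$ be its error. From now on these are regarded as ordinary
functions. By \eqref{2.4},
\begin{equation}\label{3.5}
|\partial^\gamma_{X,t}E|\le c_\gamma\Lambda K^{-40}\le c_\gamma M^{-4}.
\end{equation}
On $\R^3\times(-\infty,-K]$ define
\[
\tilde\bw=[U],\qquad\tilde\bh=(G+E')\nabla\theta+Z\bfe_3,\qquad
Z(r,z,t)=\intl_r^\infty E''(\sigma,z,t)\,\frac{d\sigma}\sigma .
\]
By \eqref{2.2}, $U$, $G$ and $E$ vanish for $r<K/3$, and there $Z$ is independent
of $r$. Thus both fields are smooth. They are supported in $|x|\le3M$, $t\ge-M$.
Since $\nabla\times(Z\bfe_3)=E''\nabla\theta$, we have
\begin{equation}\label{3.6}
\nabla\times\tilde\bh=[(G,0)+E]=[\cL U+Q(U,U)].
\end{equation}
Recall that $|\nabla\theta|=1/r\le6/R$ on $\hat\Gamma$, and $R\ge M$ on the support
of $G$. From \eqref{2.4}, \eqref{2.6} and \eqref{3.5} we therefore get, in
Cartesian coordinates,
\begin{equation}\label{3.7}
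|\partial_{x,t}^\gamma\tilde\bw|\le c_\gamma\Lambda K^{-3/2}=c_\gamma M^{1/32},
\qquad
|\partial_{x}^\gamma\tilde\bh|\le c_\gamma\big(\Lambda M^{-5/2}+M^{-3}\big).
\end{equation}

2. Let $x_*\in\R^3$ be a point with $(r,z)=Ky_*$, and put
\[
\bw(x,t)=M\tilde\bw(x+x_*,Mt-K),\qquad\bh(x,t)=M^2\tilde\bh(x+x_*,Mt-K).
\]
The supports are as stated, because $|x_*|\le3K\le M$. The equation \eqref{3.1}
follows from \eqref{1.6} and \eqref{3.6}. Since $\Lambda M^{-1/2}=M^{-9/32}$, the
bounds \eqref{3.2} and \eqref{3.3} follow from \eqref{3.7}.

3. Modulo $\cW^{1/4}$ we have $(\partial_r\Phi,\partial_z\Phi)=-2A_*\xi\sin\varphi$
and $\Psi=2\kappa A_*\cos\varphi$. As $\Lambda R^{-7/4}\le1$ on $\hat\Gamma$, this
gives
\[
|\tilde\bw|=r^{-1}\big((\partial_r\Phi)^2+(\partial_z\Phi)^2+\Psi^2\big)^{1/2}
=2\kappa|A_*|/r+O(1).
\]
Let $t=-K$ and $|x-x_*|\le1$. As $M\to\infty$, we have uniformly
$\kappa\to\sqrt2$, $r/K\to1/\sqrt2$ and
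$A_*=\frac a4\Lambda K^{-1/2}(1+o(1))$. Consequently
$|\bfe_3+\tilde\bw|=aM^{1/32}(1+o(1))$, and \eqref{3.4} holds if $M_*$ is large.
\finis

\section{Proof of Theorem \ref{thm1.3}}

We shift the time interval to $[-T,0)$. Put $m=6/(3-d)\ge4$, so that
$\alpha=1/(125m)$. Starting from a large number $M_0\ge M_*$, we define
\begin{equation}\label{4.1}
M_{n+1}=M_n^{33/32},\qquad\ell_n=M_n^{-32m},\qquad
N_n=\lceil M_n^{m-2}\rceil,\qquad T=\ell_1^2 .
\end{equation}
Note that $\ell_{n+1}=M_n^{-33m}=M_n^{-m}\ell_n$. The number $M_0$ will be chosen
large depending on $d$ and $\var$, and in particular so that $M_{n+1}\ge2M_n$. The
constants hidden in $\lesssim$ may depend on $d$, but not on $n$ or $M_0$.

\medskip
1. \emph{The iteration.} We construct smooth solenoidal fields $\bB_n$ on
$\R^3\times[-T,0]$, and finite families $\cC_n$ of disjoint closed cubes of side
$\ell_n$, such that
\begin{equation}\label{4.2}
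M_n\le|\bB_n(x,0)|\le2M_n\qquad\text{on every cube of }\cC_n .
\end{equation}
Fix a solenoidal field $\bbeta\in C_c^\infty(\{|x|<2\})$ which equals $\bfe_3$ for
$|x|\le1$. Let $\bB_0(x,t)=M_0\bbeta(x/\ell_0)$, and let $\cC_0$ consist of the
cube $[-\ell_0/2,\ell_0/2]^3$.

Suppose that $\bB_n$ and $\cC_n$ are given. Divide each cube of $\cC_n$ into
$N_n^3$ congruent cubical cells. Their side is
\begin{equation}\label{4.3}
\ell_n/N_n\ge\tfrac12M_n^2\,\ell_{n+1}>16M_n\ell_{n+1}.
\end{equation}
For each cell, with center $x_i$, we apply Theorem \ref{thm3.1} to
\[
\bb_i=\bB_n(x_i,0),\qquad a_i=\tfrac32\big(M_n/|\bb_i|\big)^{33/32}
\in[\tfrac12,2].
\]
With the resulting fields $\bw_i,\bh_i$ we set
\[
\bW_n(x,t)=\sum_i\bw_i\Big(\frac{x-x_i}{\ell_{n+1}},\frac t{\ell_{n+1}^2}\Big),
\qquad\bB_{n+1}=\bB_n+\bW_n .
\]
The $i$-th term is supported in $|x-x_i|\le8M_n\ell_{n+1}$, $|t|\le\ell_{n+1}^2$.
By \eqref{4.3} this ball lies in the interior of the $i$-th cell, so the supports
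are disjoint. Let $\cC_{n+1}$ consist of the cubes of side $\ell_{n+1}$ centered at
the points $x_i$. Since $a_i|\bb_i|^{33/32}=\frac32M_{n+1}$, \eqref{3.4} says that
$|\bb_i+\bW_n(x,0)|$ lies between $M_{n+1}$ and $2M_{n+1}$ on the $i$-th cube.
Step 3 in the proof of Theorem \ref{thm3.1} gives more precisely
\begin{equation}\label{4.4}
|\bb_i+\bW_n(x,0)|=\big(\tfrac32+o(1)\big)M_{n+1}\qquad\text{as }M_0\to\infty,
\end{equation}
uniformly in $n$, $i$ and $x$ in that cube.

It remains to compare $\bb_i$ with $\bB_n$. Summing \eqref{3.2} over the
generations $0,\dots,n-1$, we obtain
\begin{equation}\label{4.5}
|\nabla^l\bB_n|\lesssim M_n\ell_n^{-l}\quad(0\le l\le3),\qquad
|\partial_t\bB_n|\lesssim M_n^2\ell_n^{-2}.
\end{equation}
Let $\bu_i(x,t)=\bB_n(x_i+\ell_{n+1}x,\ell_{n+1}^2t)-\bb_i$. As $m\ge4$,
\eqref{4.5} implies $|\nabla^l\bu_i|\lesssim M_n^{-3}$ for $1\le l\le3$, and
$|\partial_t\bu_i|\lesssim M_n^{-6}$. Since $\bu_i(0,0)={\bf 0}$, we get
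\begin{equation}\label{4.6}
|\nabla^l\bu_i|\lesssim M_n^{-2}\quad(0\le l\le3)\qquad\text{on }
\{|x|\le8M_n\}\times[-1,0].
\end{equation}
For large $M_0$, \eqref{4.4} and \eqref{4.6} give \eqref{4.2} with $n+1$ in place
of $n$. This completes the induction.

\medskip
2. \emph{The force.} Expanding the Hall term, we find
\begin{align*}
&\cN(\bb_i+\bu_i+\bw_i)=\cN(\bb_i+\bu_i)+\cN(\bb_i+\bw_i)+\nabla\times\bk_i,\\
&\bk_i=(\nabla\times\bw_i)\times\bu_i+(\nabla\times\bu_i)\times\bw_i .
\end{align*}
By \eqref{3.2} and \eqref{4.6}, $|\nabla^l\bk_i|\lesssim M_n^{-31/32}$ for
$0\le l\le2$. Using \eqref{3.1}, the scaling and the disjointness of the supports,
we arrive at $\cN(\bB_{n+1})=\cN(\bB_n)+\nabla\times\bg_n$, where
\[
\bg_n(x,t)=\frac1{\ell_{n+1}}\sum_i(\bh_i+\bk_i)
\Big(\frac{x-x_i}{\ell_{n+1}},\frac t{\ell_{n+1}^2}\Big).
\]
This field vanishes for $|t|\ge\ell_{n+1}^2$, and by \eqref{3.3}
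\begin{equation}\label{4.7}
|\nabla^l\bg_n|\lesssim M_n^{-9/32}\,\ell_{n+1}^{-1-l}\qquad(0\le l\le2).
\end{equation}
Interpolation gives
$\|\bg_n(t)\|_{C^{1,\alpha}}\lesssim M_n^{-9/32}\ell_{n+1}^{-2-\alpha}$. Recalling
that $2/q=1-\alpha$, we conclude
\begin{equation}\label{4.8}
\|\bg_n\|_{\cX_\alpha}\lesssim M_n^{-9/32}\,\ell_{n+1}^{-\alpha}
=M_n^{-\frac9{32}+\frac{33}{125}}\le M_n^{-1/60}.
\end{equation}
The initial field satisfies $\cN(\bB_0)=\nabla\times\bg_*$ with
$\bg_*=\nabla\times\bB_0+(\nabla\times\bB_0)\times\bB_0$. We have
$|\nabla^l\bg_*|\lesssim M_0^2\ell_0^{-1-l}\le M_0^{-2}\ell_1^{-1-l}$ for $l\le2$.
As $T=\ell_1^2$, the field $\bg_*$ also obeys \eqref{4.7} and \eqref{4.8} with
$n=0$.

Now put
\[
\bB=\bB_0+\sum_{n\ge0}\bW_n,\qquad\bg=\bg_*+\sum_{n\ge0}\bg_n .
\]
On a compact subinterval of $[-T,0)$ only finitely many terms are different from
zero. Hence $\bB$ and $\bg$ are smooth in $\R^3\times[-T,0)$ and solve \eqref{1.4}.
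They vanish for $|x|\ge2\ell_0$, and $\bB(-T)=\bB_0$. By \eqref{4.8},
\begin{equation}\label{4.9}
\|\bg\|_{\cX_\alpha}\lesssim M_0^{-1/60},
\end{equation}
which is at most $\var$ for large $M_0$. In particular
$\bg\in L^2(\R^3\times(-T,0))$. Testing \eqref{1.4} with $\bB$ yields
$\frac d{dt}\|\bB\|_{L^2}^2+\|\nabla\bB\|^2_{L^2}\le\|\bg\|^2_{L^2}$. This proves
(i).

\medskip
3. \emph{The rate of blow-up.} Let $x'$ be a vertex of a cube of $\cC_n$. The waves
$\bW_k$, $k\ge n$, are supported in the interiors of the cubes of $\cC_n$, so that
$\bB(x',t)=\bB_n(x',t)$. From \eqref{4.2} and \eqref{4.5} we infer
\begin{equation}\label{4.10}
|\bB(x',t)|\ge\tfrac12M_n\qquad\text{for }0<|t|\le\ell_{n+1}^2 .
\end{equation}
Given $t\in[-T,0)$, choose $n\ge0$ with $\ell_{n+2}^2\le|t|\le\ell_{n+1}^2$. Then
$\bB(t)=\bB_{n+1}(t)$. By \eqref{4.1} and $64(33/32)^2<69$,
\[
M_{n+1}\le|t|^{-1/(64m)},\qquad M_n\ge|t|^{-1/(69m)} .
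\]
Observe that $\alpha<1/(69m)<1/(64m)<2\alpha$. If $M_0$ is large, then $|t|\le T$
is so small that the constants in \eqref{4.5} and \eqref{4.10} can be absorbed.
Thus
\begin{equation}\label{4.11}
\|\bB(t)\|_{L^\infty}\ge|t|^{-\alpha},\qquad
\|\nabla^l\bB(t)\|_{L^\infty}\le|t|^{-2\alpha-l/2}\quad(0\le l\le2),
\end{equation}
which contains (ii).

\medskip
4. \emph{The singular set.} Let $\Sigma$ be the compact set of all points which lie
in a cube of $\cC_n$ for every $n$. A point outside $\Sigma$ has a neighborhood in
which $\bB=\bB_n$ for some $n$, and there $\bB$ is smooth up to $t=0$. A point of
$\Sigma$ lies within distance $2\ell_n$ of a vertex of a cube of $\cC_n$, for every
$n$, and so it is singular by \eqref{4.10}. Therefore $\Sigma(\bB)=\Sigma$.
Finally, $3(m-2)=md$ gives
\[
N_n^3\ge M_n^{md}=(\ell_n/\ell_{n+1})^d .
\]
Lemma \ref{lemA.3} shows that $\mathscr H^d(\Sigma)>0$, and (iii) is proved. \finis

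\begin{rem}
The lower bound for $N_n$ was used only in the last step. With $N_n=1$ and $m=4$
the same proof gives a solution which is singular at a single point, with
$\alpha=1/500$.
\end{rem}

\section{Proof of Theorem \ref{thm1.4}}

Let $\bB$ and $\bg$ be the fields of Section 4. Since
$(\nabla\times\bB)\times\bB=\nabla\cdot(\bB\otimes\bB)-\frac12\nabla|\bB|^2$, the
equation \eqref{1.1} with $\bbf={\bf 0}$ and $\bv(-T)={\bf 0}$ can be written as
\begin{equation}\label{5.1}
\bv(t)=\intl_{-T}^te^{(t-s)\Delta}\,\mathbb P\,\nabla\cdot
(\bB\otimes\bB-\bv\otimes\bv)(s)\,ds,
\end{equation}
where $\mathbb P$ is the Helmholtz projection. We use two classical facts (see
e.g.\ \cite{lem}). First, for a force which is smooth with compact spatial support,
the Navier-Stokes equations with zero initial velocity have a local solution which
is smooth in time with values in every $W^{k,2}(\R^3)$, and this solution can be
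continued as long as it stays bounded. Second, the estimates of the Oseen kernel
give
\begin{equation}\label{5.2}
\|e^{\sigma\Delta}\mathbb P\nabla\cdot\bF\|_{C^\gamma}
\le c\,\sigma^{-(1+\gamma)/2}\|\bF\|_{L^\infty}
\qquad(0<\sigma\le1,\ 0\le\gamma<1).
\end{equation}
Recall that $\alpha\le1/500$, and that $T\to0$ as $M_0\to\infty$.

\medskip
1. As long as $\|\bv\|_{L^\infty}\le1$, it follows from \eqref{4.11}, \eqref{5.1},
\eqref{5.2} and $|s|\ge t-s$ that
\[
\|\bv(t)\|_{C^{9/10}}\lesssim\intl_{-T}^t(t-s)^{-\frac{19}{20}}|s|^{-4\alpha}ds
\lesssim T^{\frac1{20}-4\alpha}.
\]
For large $M_0$ the resulting bound is less than $\frac12$. Hence $\bv$ exists and
is smooth on all of $[-T,0)$, and $\|\bv(t)\|_{C^{9/10}}\le1$.

\medskip
2. Let $Y(t)=\sup_{-T\le s\le t}|s|^{4\alpha}\|\nabla\bv(s)\|_{L^\infty}$, which is
finite for $t<0$. By \eqref{4.11}, for $s\le t$,
\[
\|\nabla(\bB\otimes\bB-\bv\otimes\bv)(s)\|_{L^\infty}
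\lesssim\big(1+T^{1/2}Y(t)\big)|s|^{-\frac12-4\alpha}.
\]
We differentiate \eqref{5.1} and apply \eqref{5.2} with $\gamma\in\{0,\alpha\}$.
This gives
\begin{align*}
\|\nabla\bv(t)\|_{C^\gamma}
&\lesssim\big(1+T^{1/2}Y(t)\big)
\intl_{-\infty}^t(t-s)^{-\frac{1+\gamma}2}|s|^{-\frac12-4\alpha}ds\\
&\lesssim\big(1+T^{1/2}Y(t)\big)|t|^{-4\alpha-\gamma/2}.
\end{align*}
For small $T$ the case $\gamma=0$ shows that $Y\lesssim1$. The case $\gamma=\alpha$
then yields $\|\bv(t)\|_{C^{1,\alpha}}\lesssim|t|^{-5\alpha}$.

\medskip
3. The pair $(\bv,\bB)$ solves \eqref{1.1}--\eqref{1.3} with $\bbf={\bf 0}$ and with
the electromotive force
\[
\tilde\bg=\bg+\bB\times\bv ,
\]
which is smooth for $t<0$ and vanishes for $|x|\ge1$. Interpolating in
\eqref{4.11}, we have $\|\bB(t)\|_{C^{1,\alpha}}\lesssim|t|^{-1/2-3\alpha}$. Hence
\[
\|(\bB\times\bv)(t)\|_{C^{1,\alpha}}\lesssim|t|^{-\frac12-8\alpha},\qquad
\|(\bB\times\bv)(t)\|_{L^\infty}\le|t|^{-2\alpha}.
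\]
Together with \eqref{4.9} this implies
$\|\tilde\bg\|_{\cX_\alpha}\lesssim M_0^{-1/60}+T^{1/4}$, which is at most $\var$
for large $M_0$. The properties (ii) and (iii) concern only $\bB$, and they were
proved in Section 4. The energy identity for \eqref{1.1}--\eqref{1.3} shows that
$\bv$ has finite energy.

\medskip
4. Adding the curl of \eqref{1.1} to \eqref{1.2} cancels the Hall term (cf.\
\cite{cw2}). The field $\bV=\bB+\nabla\times\bv$ thus solves
\[
\partial_t\bV-\Delta\bV=\nabla\times(\tilde\bg-\bV\times\bv),\qquad
\bV(-T)=\bB_0 .
\]
By Duhamel's formula and $|\bv|\le1$,
\[
\|\bV(t)\|_{L^\infty}\lesssim M_0+\|\tilde\bg\|_{\cX_\alpha}
+T^{1/2}\sup_{-T\le s\le t}\|\bV(s)\|_{L^\infty}.
\]
For small $T$ the last term can be absorbed, and so $\bV$ is bounded. \finis

\begin{rem}\label{rem5.1}
Delete the Hall term from \eqref{1.2}, and keep the data $({\bf 0},\bB_0)$ and the
force $\tilde\bg$. In the integral form of the resulting MHD system, the data and
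the force contribute $O(M_0)$ in $L^\infty(\R^3\times(-T,0))$. By \eqref{5.2} the
bilinear term has norm $O(T^{1/2})$ on this space. Since $M_0T^{1/2}=M_0^{1-33m}$
is small, the contraction principle gives a solution which is bounded on the whole
interval.
\end{rem}

\appendix
\section{Auxiliary Lemmas}

The first two lemmas use the notation of Section 2.

\begin{lem}\label{lemA.1}
Let $\mu>0$ and $f\in S^{\mu+1}_\Gamma$. Then there is $A\in S^\mu_\Gamma$ with
$\cT A=f$.
\end{lem}

{\bf Proof}: We use the variables $(y,\tau)$. As $2\tau\le R\le3\tau$ on $\Gamma$, a
smooth function $A$ supported in $\Gamma$ belongs to $S^\mu_\Gamma$ if and only if
\begin{equation}\label{A.1}
|\partial_y^\gamma(\tau\partial_\tau)^lA|\le c_{\gamma,l}\,\Lambda\,
\tau^{-\frac12-\mu}\qquad\text{for all }\gamma,l .
\end{equation}
The function
\[
A(y,\tau)=\tau^{-1/2}\intl_\tau^\infty e^{\kappa(y)^2(\tau-\sigma)/M}
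\sigma^{1/2}f(y,\sigma)\,d\sigma
\]
is smooth, is supported in $\Gamma$, and solves $\cT A=f$. On the support of the
integrand $|\tau-\sigma|\le M$, so the exponential and all its $y$-derivatives are
bounded. Therefore
\[
|\partial_y^\gamma A|\le c_\gamma\Lambda\,\tau^{-1/2}
\intl_\tau^\infty\sigma^{-1-\mu}d\sigma
=\frac{c_\gamma}\mu\,\Lambda\,\tau^{-\frac12-\mu}.
\]
This is \eqref{A.1} for $l=0$. The other cases follow by induction from
$\tau\partial_\tau A=(\kappa^2\tau/M-\frac12)A-\tau f$ and $\tau\le M$. \finis

\begin{lem}\label{lemA.2}
Let $f\in S^{\mu+1}$. Then $F(X,t)=\int_{-\infty}^tf(X,s)\,ds$ belongs to $S^\mu$.
\end{lem}

{\bf Proof}: If $(X,s)\in\hat\Gamma$ and $s\le t\le-K$, then $(X,t)\in\hat\Gamma$.
Hence $F$ is supported in $\hat\Gamma$. By \eqref{2.2}, the integrand vanishes for
$|s|>R/2$. Thus $|\partial_X^\gamma F|\le R\sup_s|\partial_X^\gamma f(X,s)|$, which
is the required bound. For derivatives involving $t$ we use $\partial_tF=f$. \finis

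\begin{lem}\label{lemA.3}
Let $0<d\le3$, $\ell_n\downarrow0$, and let $N_n\in\N$ satisfy
\[
\ell_{n+1}<\ell_n/N_n,\qquad N_n^3\ge(\ell_n/\ell_{n+1})^d .
\]
Let $\cC_0$ consist of one closed cube of side $\ell_0$. Let $\cC_{n+1}$ arise by
dividing each cube of $\cC_n$ into $N_n^3$ congruent cubical cells, and keeping in
each cell the concentric closed cube of side $\ell_{n+1}$. Then the set
$\Sigma=\bigcap_n\bigcup\cC_n$ satisfies $\mathscr H^d(\Sigma)>0$.
\end{lem}

{\bf Proof}: Let $\lambda$ be the probability measure on $\Sigma$ which gives to
each cube of $\cC_n$ the mass
\[
\lambda_n=\prod_{k<n}N_k^{-3}\le(\ell_n/\ell_0)^d .
\]
Consider a ball of radius $\varrho$ with $\ell_{n+1}\le\varrho<\ell_n$. The cubes
of $\cC_n$ are disjoint, so the number of those which meet the ball is bounded by an
absolute constant. In each of them the ball meets at most
$(2+2\varrho N_n/\ell_n)^3$ cells, and every cell has mass $\lambda_{n+1}$. The
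measure of the ball is therefore at most
\[
c\big(\lambda_{n+1}+(\varrho/\ell_n)^3\lambda_n\big)\le2c\,(\varrho/\ell_0)^d .
\]
If balls of radii $\varrho_k<\ell_0$ cover $\Sigma$, it follows that
$\sum_k\varrho_k^d\ge\ell_0^d/(2c)$. Hence $\mathscr H^d(\Sigma)>0$. \finis

\end{document}
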